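\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}[1]{\mathcal{F}^{(#1)}}
\newcommand{\EFO}[1]{\mathrm{EFO}^{(#1)}_{\ell}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{One Integral Determines the Optimal Competitive Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider truthful auctions that sell a digital good to $n$ bidders and must earn a fixed fraction of a benchmark on every input. Chen, Gravin and Lu characterized the achievable ratios for monotone benchmarks by an infinite family of inequalities, one for each upward closed set. We show that a single inequality suffices for every benchmark that is also symmetric and grows at most linearly when all bids are scaled up. The optimal ratio is then the expectation of the benchmark under the equal revenue distribution, divided by $n$.

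We go on to improve the best known guarantees for three problems. For every $\delta>0$ we give a polynomial-time auction whose ratio against $\F2$ is within $\delta$ of the optimal constant $2.4287\ldots$; the best previous explicit auction has ratio $3.12$. For $\ell$-unit auctions against the envy-free benchmark, we show that the optimal ratio tends to the same constant as $\ell$ grows; the previous upper bound tends to $3.4287\ldots$. For bidders who arrive online in random order, the optimal ratio was known to lie between $4$ and $4.12$. We show that it is exactly $4$.
\end{abstract}

\section{Introduction}

A seller who has no prior on the values of her buyers can still ask for a revenue guarantee. She fixes a benchmark $f$, which assigns a target revenue to each vector of values, and looks for a truthful auction that always earns at least $f/\lambda$ in expectation. The least such $\lambda$ is the optimal competitive ratio of $f$. The basic setting is that of a digital good, where supply is unlimited. The usual benchmark is $\F2$, the best revenue of a single price at which at least two bidders buy.

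There is a standard lower bound, due to Goldberg, Hartline, Karlin and Saks~\cite{GHKS04}. Let $\bB$ consist of $n$ independent values with $\Prob[B_i\ge t]=1/t$ for $t\ge1$. No price earns more than $1$ from such a bidder, so $\lambda\ge\E[f(\bB)]/n$. When is this bound tight?

Chen, Gravin and Lu~\cite{CGL14} proved that a monotone benchmark admits ratio $\lambda$ if and only if
\begin{equation}\label{eq:cgl}
\E\big[f(\bB)\ind_S(\bB)\big]\le\lambda\sum_{i=1}^n\Prob\big[\bB_{-i}\in S_{\downarrow i}\big]
\end{equation}
for every upward closed $S\subseteq[1,\infty)^n$, where $S_{\downarrow i}$ is the projection of $S$ that forgets coordinate $i$. The standard bound is the case $S=[1,\infty)^n$. They showed that this case is the worst one for $\F2$ and for the best Vickrey revenue $\max_k k\,b_{(k+1)}$. Their argument is an induction on $n$ that uses two special features of these benchmarks: they ignore the highest bid, and the gain from adding a lowest bidder decreases in the other bids. Our main theorem needs neither feature. Call $f$ \emph{subhomogeneous} if $f(c\bb)\le cf(\bb)$ for all $c\ge1$.

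\medskip
\noindent\textbf{Theorem 1.} (Characterization) For every $n\ge2$ and every symmetric, monotone, subhomogeneous benchmark $f$, the optimal competitive ratio is
\[
\frac1n\int_{[1,\infty)^n}f(\bb)\prod_{i=1}^n\frac{\mathrm{d}b_i}{b_i^2}.
\]

Thus the standard bound is tight for every monotone benchmark that depends neither on the names of the bidders nor on the unit of money. Both optimality results of~\cite{CGL14} are special cases, and none of the three hypotheses can be dropped. The proof is short and does not use the characterization~\eqref{eq:cgl}. Its main step is to describe a bid vector by the \emph{ratios of consecutive bids}. These ratios are independent under the equal revenue distribution, and the cost of collecting the whole benchmark from the highest bidder decreases in each of them.

In particular, we obtain the optimal ratio for each benchmark $\F m$, in which at least $m$ bidders must buy. As $n$ grows it increases to a limit $\lambda^{(m)}_\infty$, with $\lambda^{(2)}_\infty=2.4287\ldots$ and $\lambda^{(3)}_\infty=1.8610\ldots$.

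Two questions raised at the end of~\cite{CGL14} concern the complexity of the optimal auction and its extension to limited supply. For $\ell$ units the natural benchmark is the envy-free revenue $\EFO2$ of Hartline and Yan~\cite{HY11}. The best known ratio against it tends to $\lambda^{(2)}_\infty+1$ as $\ell$ grows, and it is conjectured in~\cite{CGL15} that $\lambda^{(2)}_\infty$ is always achievable. One construction makes progress on both questions.

\medskip
\noindent\textbf{Theorem 2.} (Efficiency and limited supply) For every $\delta>0$ there is a polynomial-time digital goods auction with ratio $\lambda^{(2)}_\infty+\delta$ against $\F2$. For all sufficiently large $\ell$ and any number of bidders, a polynomial-time $\ell$-unit auction has the same ratio against $\EFO2$.
\medskip

This proves the conjecture in the limit of large supply, though not for each fixed $\ell$. Our last result is exact. In the model of Koutsoupias and Pierrakos~\cite{KP13}, bidders arrive in random order and each must be served or rejected on arrival. They proved a lower bound of $4$, and the best upper bound was $4.12$~\cite{CGL15}.

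\medskip
\noindent\textbf{Theorem 3.} (Online auctions) The optimal competitive ratio of an online auction against $\F2$ is $4$. It is attained in polynomial time.

\subsection{Related Work}

Competitive auctions and the random sampling method go back to Goldberg, Hartline and Wright~\cite{GHW01}; see~\cite{GHKSW06} for the framework and the benchmarks $\F m$. Hartline and McGrew~\cite{HM05} found optimal three-bidder auctions for a family of benchmarks. They also converted a small optimal auction into a large one, with ratio $3.25$. Theorem~\ref{th:efficient} follows this plan with a different conversion, whose loss is arbitrarily small. To our knowledge, the best earlier explicit auction is that of Ichiba and Iwama~\cite{II10}, with ratio $3.12$. The procedure of~\cite{CGL14} works on a table of all bid vectors, and recent work still treats it as an inefficient black box~\cite{PSSS26}.

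The work closest to ours is that of Chen, Gravin and Lu. From~\cite{CGL14} we take the description of an auction by monotone payment functions, and the idea of charging a bid vector to its highest bidder and then applying a correlation inequality. They apply that inequality to the increments of the benchmark, in the original coordinates. Their induction also handles other weighted maxima of order statistics, as is used in~\cite{CGL15}, so the ratios for $\F m$ could be obtained by their method too. The iteration in our proof is a form of matrix scaling~\cite{Sinkhorn64}, close to proportional allocation for bipartite matching~\cite{AZM18}. Hartline, Johnsen and Li~\cite{HJL20} showed, in a single-item setting, that the standard lower bound method is not tight for all benchmarks.

The limited supply bound of~\cite{CGL15} is $\lambda^{(2)}_\ell+(\ell-2)/\ell$, where $\lambda^{(2)}_\ell$ is the optimal digital goods ratio for $\ell$ bidders.\footnote{The abstract of~\cite{CGL15} quotes the limit as $3.24$; the formula in its theorem tends to $3.4287\ldots$.} The same paper reduces the online problem to an offline one by conditioning on the last arrival. We use this reduction. The difference is that~\cite{CGL15} replaces the resulting offline target by a monotone upper bound, whereas we exploit the fact that the target is not monotone.

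\section{Preliminaries}

There are $n\ge2$ unit-demand bidders with bids in a domain $D$, which is $[1,\infty)$ or $(0,\infty)$. We write $b_{(1)}\ge\dots\ge b_{(n)}$ for the sorted entries of $\bb$, and $\bb_{-i}$ for $\bb$ without entry $i$.

A deterministic auction is truthful when a winner still wins after raising his bid, winners pay their threshold bids, and losers pay nothing. A randomized auction is \emph{truthful} if it is a distribution over such auctions. For digital goods we may therefore assume that bidder $i$ receives either no offer or a price, drawn from a distribution that depends only on $\bb_{-i}$, and that he buys if his bid is at least the price~\cite{GHKSW06}. Any such family of distributions defines a truthful auction. It is \emph{anonymous} if the distribution depends only on the multiset of other bids. We write $\A(\bb)$ for the expected revenue of an auction $\A$.

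A benchmark is a Borel function $f:D^n\to[0,\infty)$. It is \emph{monotone} if it is non-decreasing in each bid, and \emph{homogeneous} if $f(c\bb)=cf(\bb)$.

\begin{definition}
A benchmark $f$ is \emph{$\lambda$-attainable} if some truthful auction $\A$ satisfies $\lambda\A(\bb)\ge f(\bb)$ for all $\bb\in D^n$. We then say that $\A$ has ratio $\lambda$ against $f$.
\end{definition}

For $2\le m\le\min(n,\ell)$ we consider two benchmarks.
\begin{itemize}
\item $\F m(\bb)=\max_{m\le k\le n}k\,b_{(k)}$. On fewer than $m$ bids we let $\F m=0$.
\item $\EFO m(\bb)=\max_\pi\sum_k\pi_k\,k\,b_{(k)}$, where $\pi$ ranges over probability distributions on $\{m,\dots,n\}$ with mean at most $\ell$. For $m=2$ this is the $\ell$-unit envy-free benchmark, which~\cite{CGL15} writes as a concave envelope. For $\ell\ge n$ it equals $\F m$.
\end{itemize}

The \emph{equal revenue} distribution has density $t^{-2}$ on $[1,\infty)$. Throughout, $T$ is one draw from it, and $\bB$ and $\bB'$ are vectors of $n$ and $n-1$ independent draws. We use three classical facts.

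\begin{fact}[R\'enyi~\cite{Renyi53}]\label{f:renyi}
The gaps between consecutive order statistics of i.i.d.\ exponential variables, together with their minimum, are independent. As $\ln T$ is exponential, the ratios $B'_{(j)}/B'_{(j+1)}$ for $1\le j\le n-1$ are independent, where $B'_{(n)}=1$.
\end{fact}

\begin{fact}[Harris~\cite{Harris60}]\label{f:harris}
Let $g$ and $h$ be bounded functions of finitely many independent real random variables. If $g$ is non-decreasing and $h$ is non-increasing in each variable, then $\E[gh]\le\E[g]\,\E[h]$.
\end{fact}

\begin{fact}[Daniels~\cite{Daniels45}]\label{f:daniels}
Take $r$ independent uniform variables on $[0,1]$, and let $c>r$. The probability that for every $k$ the $k$-th smallest exceeds $k/c$ is $1-r/c$.
\end{fact}

\section{Characterization of Subhomogeneous Benchmarks}

\begin{theorem}\label{th:main}
Let $f$ be a symmetric monotone benchmark that is either subhomogeneous on $[1,\infty)^n$ or homogeneous on $(0,\infty)^n$, and let $\lambda>0$. Then $f$ is $\lambda$-attainable if and only if
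\begin{equation}\label{eq:main}
\E[f(\bB)]\le\lambda n .
\end{equation}
In that case the auction can be taken to be anonymous.
\end{theorem}

\begin{proof}
\emph{Necessity.} This is the argument of~\cite{GHKS04}. We discretize it so that no measurability is required of the auction. Fix $\eta>0$ and round each $B_i$ up to a power of $1+\eta$. Whatever the other bids are, a price $p$ is accepted with probability at most $(1+\eta)/p$. The expected revenue is thus at most $(1+\eta)n$, while the expected benchmark is at least $\E[f(\bB)]$. Let $\eta\to0$.

\medskip
\emph{Sufficiency.} Assume~\eqref{eq:main}. We shall give each multiset $\by$ of $n-1$ bids a weight $a(\by)$, and divide $f(\bb)$ among the bidders in proportion to the weights $a(\bb_{-i})$. We first work on $[1,\infty)$. Monotonicity and subhomogeneity give
\begin{equation}\label{eq:finite}
\E[f(T,\by)]\le\E[f(y_{(1)}T,\by)]\le y_{(1)}\,\E[f(T,1,\dots,1)]\le y_{(1)}\lambda n .
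\end{equation}
Let $i^*$ be the index of the largest entry of $\bB$, which is almost surely unique.

\begin{claim}\label{cl:corr}
For every symmetric upward closed Borel set $X\subseteq[1,\infty)^{n-1}$,
\[
\E\big[f(\bB)\ind_X(\bB_{-i^*})\big]\le\lambda n\,\Prob[\bB'\in X].
\]
\end{claim}

\begin{proof}
Define
\[
h(\by)=\int_{y_{(1)}}^\infty\frac{f(t,\by)}{t^2}\dd t=\frac{\E[f(y_{(1)}T,\by)]}{y_{(1)}}.
\]
This function is bounded by~\eqref{eq:finite}. By symmetry, the left side of the claim is $n\,\E[h(\bB')\ind_X(\bB')]$. Taking $X$ to be the whole space shows that $\E[h(\bB')]=\E[f(\bB)]/n\le\lambda$.

Regard $h$ and $\ind_X$ as functions of the ratios $r_j=y_{(j)}/y_{(j+1)}$, where $y_{(n)}=1$. Multiplying one ratio $r_j$ by $c\ge1$ multiplies the $j$ largest entries of $\by$ by $c$ and fixes the others. The new vector $\by'$ satisfies $\by\le\by'\le c\by$ and $y'_{(1)}=cy_{(1)}$. Hence $\ind_X(\by')\ge\ind_X(\by)$, and
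\[
h(\by')\le\frac{\E[f(cy_{(1)}T,c\by)]}{cy_{(1)}}\le h(\by).
\]
The claim follows from Facts~\ref{f:renyi} and~\ref{f:harris}.
\end{proof}

\begin{claim}\label{cl:weights}
For every $\mu>\lambda$ there is a symmetric non-increasing function $a:[1,\infty)^{n-1}\to(0,1]$ such that, with $s(\bb)=\sum_ia(\bb_{-i})$, the function
\[
x_\mu(t;\by)=f(t,\by)\,\frac{a(\by)}{s(t,\by)}
\]
satisfies $\E[x_\mu(T;\by)]\le\mu$ for every $\by$.
\end{claim}

\begin{proof}
Start with $a_0=1$ and define
\[
s_k(\bb)=\sum_ia_k(\bb_{-i}),\qquad
I_k(\by)=\E\left[\frac{f(T,\by)}{s_k(T,\by)}\right],\qquad
a_{k+1}(\by)=\frac{\mu}{\max\{\mu,I_k(\by)\}} .
\]
If $a_k$ is positive, then $I_k$ is finite, by~\eqref{eq:finite} and $s_k(t,\by)\ge a_k(\by)$. If $a_k$ is non-increasing, then $I_k$ is non-decreasing, since $f$ is monotone. By induction, every $a_k$ is positive, symmetric, Borel and non-increasing. Moreover $a_1\le a_0$, and $a_k\le a_{k-1}$ implies $I_k\ge I_{k-1}$ and so $a_{k+1}\le a_k$. Thus $a_k$ decreases pointwise to a symmetric non-increasing function $a$.

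We show that the set $X=\{\by:a(\by)=0\}$, which is symmetric and upward closed, is empty. For $\by\in X$ and large $k$ we have $a_{k+1}(\by)<1$, and therefore $a_k(\by)I_k(\by)\ge a_{k+1}(\by)I_k(\by)=\mu$. By Fatou's lemma and symmetry,
\begin{align*}
\mu n\,\Prob[\bB'\in X]&\le\liminf_k\ n\,\E\big[\ind_X(\bB')\,a_k(\bB')\,I_k(\bB')\big]\\
&=\liminf_k\ \E\left[f(\bB)\sum_i\ind_X(\bB_{-i})\frac{a_k(\bB_{-i})}{s_k(\bB)}\right].
\end{align*}
The inner sum is at most $1$. If $\bB_{-i^*}\notin X$, it tends to $0$: the numerators of its non-zero terms tend to $0$, while $s_k(\bB)\ge a(\bB_{-i^*})>0$. Since $f(\bB)$ is integrable, dominated convergence and Claim~\ref{cl:corr} give
\[
\mu n\,\Prob[\bB'\in X]\le\E\big[f(\bB)\ind_X(\bB_{-i^*})\big]\le\lambda n\,\Prob[\bB'\in X].
\]
So $X$ has probability $0$. A non-empty upward closed set has positive probability, and hence $X=\emptyset$.

Finally, $aI_k\le a_{k+1}I_k\le\mu$ for all $k$, and $s_k$ decreases to $s$. Monotone convergence gives $\E[x_\mu(T;\by)]\le\mu$.
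\end{proof}

Note that $x_\mu(t;\by)$ is non-decreasing in $t$ and that $\sum_ix_\mu(b_i;\bb_{-i})=f(\bb)$. Next we remove the slack $\mu-\lambda$ and return to the domain $D$.

\begin{claim}\label{cl:limit}
There are numbers $x(t;\by)\ge0$, indexed by $t\in D$ and by multisets $\by$ of $n-1$ bids in $D$, that are non-decreasing in $t$ and satisfy
\[
\sum_ix(b_i;\bb_{-i})=f(\bb)\ \text{ for all }\bb,\qquad
\int_D\frac{x(t;\by)}{t^2}\dd t\le\lambda\ \text{ for all }\by .
\]
\end{claim}

\begin{proof}
For a non-negative non-decreasing function, the integral bound is equivalent to the inequalities
\[
\sum_{j=1}^r x(t_j;\by)\left(\frac1{t_j}-\frac1{t_{j+1}}\right)\le\mu
\]
for all $\mu>\lambda$ and all $t_1<\dots<t_r$ in $D$, where $t_{r+1}=\infty$. All requirements are now closed conditions on finitely many coordinates of the compact space $\prod_{t,\by}[0,f(t,\by)]$. It is enough to satisfy any finite set of them. Take $\mu>\lambda$ no larger than any value of $\mu$ in that set. If $D=[1,\infty)$, use $x_\mu$. If $D=(0,\infty)$, let $\theta$ be the least bid that occurs, and use $\theta\,x_\mu(t/\theta;\by/\theta)$ on the coordinates involved. This works because $f$ is then homogeneous, and because the integral of the rescaled function against $t^{-2}$ over $[\theta,\infty)$ is $\E[x_\mu(T;\by/\theta)]$.
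\end{proof}

It remains to turn payments into prices. Fix $\by$, and let $\nu$ be the measure on $D$ that gives $D\cap(0,t]$ the mass $x(t^+;\by)$, the right limit at $t$. When $D=(0,\infty)$, the integral bound forces $x(0^+;\by)=0$, so $\nu$ exists in this case too. A monotone function equals its right limit almost everywhere, so
\[
\int_D\frac{\nu(\mathrm{d}p)}{p}=\int_D\int_p^\infty\frac{\mathrm{d}t}{t^2}\,\nu(\mathrm{d}p)=\int_D\frac{x(t^+;\by)}{t^2}\dd t\le\lambda .
\]
To a bidder whose opponents bid $\by$, offer a price drawn from $\nu(\mathrm{d}p)/(\lambda p)$, and make no offer with the remaining probability. If he bids $t$, he pays $x(t^+;\by)/\lambda\ge x(t;\by)/\lambda$ in expectation. This anonymous auction earns at least $f(\bb)/\lambda$ on every $\bb$.
\end{proof}

\section{Simple Examples}

Consider $f(\bb)=n(b_1\cdots b_n)^{1/n}$. It depends on the highest bid, so the induction of~\cite{CGL14} does not apply. Since $\E[T^{1/n}]=n/(n-1)$, Theorem~\ref{th:main} gives the optimal ratio $(\frac n{n-1})^n$. For $n=2$ the ratio is $4$ and the auction is easy to write down. When the opponent bids $y$, offer $y$ with probability $1/2$, and offer prices $p>y$ with density $\sqrt y\,p^{-3/2}/4$. A bidder with bid $t\ge y$ then pays $\sqrt{ty}/2=f(t,y)/4$.

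Each of the following benchmarks violates exactly one hypothesis of the theorem, and its optimal ratio exceeds $\E[f(\bB)]/n$.
\begin{itemize}
\item \emph{Monotonicity.} Let $n=2$ and $f=b_1\ind[b_1=b_2]$. The expectation is $0$, but the input $(1,1)$ forces a ratio of at least $1/2$.
\item \emph{Subhomogeneity.} Let $n=2$ and $f=H\ind[b_{(2)}\ge H]$ with $H>1$. Then $\E[f(\bB)]/2=1/(2H)$, but the input $(H,H)$ forces a ratio of at least $1/2$.
\item \emph{Symmetry.} Let $n=3$ and $f=\min(b_1,b_2)$. Then $\E[f(\bB)]/3=2/3$. On the input $(HB_1,HB_2,1)$ the benchmark has mean $2H$ and the revenue has mean at most $2H+1$. Letting $H\to\infty$ shows that the ratio is at least $1$.
\end{itemize}

\section{The Optimal Ratio for $\F m$}

From now on $D=(0,\infty)$. For $0<x<1$ and $0\le j\le n$, let
\[
p_{n,j}(x)=\binom nj\Big(\frac{jx}n\Big)^j\Big(1-\frac{jx}n\Big)^{n-j-1}(1-x),\qquad\text{with }0^0=1.
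\]

\begin{proposition}\label{pr:Fm}
For $2\le m\le n$, the optimal competitive ratio against $\F m$ is
\[
\lambda^{(m)}_n=1+\sum_{j=m}^n\int_0^1\frac{p_{n,j}(x)}{x^2}\dd x .
\]
It is non-decreasing in $n$ and has a limit $\lambda^{(m)}_\infty\le\lambda^{(2)}_\infty$. Moreover,
\[
\lambda^{(2)}_\infty=2-\frac1e+\sum_{j\ge1}\frac{(-1)^{j-1}}{j\cdot j!}<\frac52,
\qquad
\lambda^{(3)}_\infty=\lambda^{(2)}_\infty-\frac{1+e^{-2}}2<2 .
\]
\end{proposition}

The case $m=2$ is the result of~\cite{GHKS04,CGL14}. For online auctions we shall need $\lambda^{(3)}_\infty<2$.

\begin{proof}
For $c>n$, let $\kappa$ be the largest $k$ with $kB_{(k)}\ge c$, or $0$ if there is none. Its law is given by a classical computation. The variables $1/B_i$ are uniform on $[0,1]$. We have $\kappa=j$ exactly when $j$ of them are at most $j/c$ and, for each $k$, the $k$-th smallest of the others exceeds $(j+k)/c$. Rescale the interval $(j/c,1]$ and apply Fact~\ref{f:daniels} with parameters $n-j$ and $c-j$. This gives
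\[
\Prob[\kappa=j]=\binom nj\Big(\frac jc\Big)^j\Big(1-\frac jc\Big)^{n-j}\frac{c-n}{c-j}=p_{n,j}(n/c).
\]
Since $\F m(\bB)\ge n$, we have $\E[\F m(\bB)]=n+\int_n^\infty\Prob[\kappa\ge m]\dd c$. The substitution $x=n/c$ and Theorem~\ref{th:main} give the formula.

Among $n+1$ equal revenue draws, the lowest has mean $(n+1)/n$. Conditional on it, the other $n$ divided by it are independent equal revenue draws. Deleting the lowest bid does not increase $\F m$, so $(n+1)\lambda^{(m)}_{n+1}\ge\frac{n+1}n\cdot n\lambda^{(m)}_n$. This proves monotonicity in $n$. Also $\lambda^{(m)}_n\le\lambda^{(2)}_n$, because $\F m\le\F2$.

Using $\sum_jp_{n,j}=1$, we find for $n\ge3$ that
\begin{align*}
\lambda^{(2)}_n&=1+\int_0^1\frac{1-(1-x)(1-x/n)^{n-2}}x\dd x,\\
\lambda^{(2)}_n-\lambda^{(3)}_n&=\int_0^1\frac{2(n-1)}n\Big(1-\frac{2x}n\Big)^{n-3}(1-x)\dd x .
\end{align*}
Both integrands lie in $[0,2]$. They converge to $(1-e^{-x})/x+e^{-x}$ and to $2(1-x)e^{-2x}$, and integration yields the stated limits. The alternating series is less than $1-\frac14+\frac1{18}$, which gives both inequalities.
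\end{proof}

\section{Efficient Auctions and Limited Supply}

An $\ell$-unit auction must have at most $\ell$ winners for every outcome of its coins.

\begin{theorem}\label{th:efficient}
Fix $m\ge2$ and $\delta>0$. There is an $\ell_0$ such that, for all $\ell\ge\ell_0$ and $n\ge m$, some truthful $\ell$-unit auction has ratio $\lambda^{(m)}_\infty+\delta$ against $\EFO m$. If bids lie in $\{1,\dots,2^L\}$, it can be run in expected time polynomial in $n$, $L$ and $\log\ell$.
\end{theorem}

Taking $\ell=\max(n,\ell_0)$ gives a digital goods auction against $\F m$ for every $n$. On the other hand, $\ell$ bidders with $\ell$ units form a digital goods problem, with optimal ratio $\lambda^{(m)}_\ell$. So the optimal $\ell$-unit ratio, in the worst case over $n$, converges to $\lambda^{(m)}_\infty$.

The idea is to simulate an optimal auction of constant size. The few highest bidders take part with their own bids. All others are represented by identical \emph{phantom} bidders. Whatever the phantoms pay in the simulation is collected from the real low bidders by a lottery.

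\subsection{The Auction}

Write $\lambda=\lambda^{(m)}_\infty$. Let $K>m+11$ be an integer, and let $\eps=1/K$. Let $k_0$ be a positive multiple of $K$ with $\sum_{k\ge k_0}2e^{-2\eps^4k}\le\eps$, and put $\ell_0=4k_0K^K$. The auction draws $J$ uniformly from $\{0,\dots,K-1\}$ and sets
\[
M=k_0K^J,\qquad N=3KM .
\]
Note that $\eps\ell\ge3M+1\ge K+1$.

Let $\A_N$ be an anonymous digital goods auction for $N$ bids in $[0,\infty)$ with ratio $(1+\eps)\lambda$ against $\F m$. One exists, even with ratio $\lambda$: ignore the zeros among a bidder's opponents, and use the optimal auction of Theorem~\ref{th:main} for the resulting number of bidders. The factor $1+\eps$ leaves room for rounding.

\paragraph{Sampling.} Rank the bidders by decreasing bid, breaking ties by index. Put each bidder in a sample independently with probability $\eps$. Sampled bidders lose. Any other bidder is \emph{high} if fewer than $2\eps M$ sampled bidders rank ahead of him, and \emph{low} otherwise. For each bid value $p$ in the sample, estimate the demand of the low bidders by the integer
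\[
d(p)=\max\big\{0,\ (K-2)\cdot\#\{\text{sampled bids}\ge p\}-3M\big\}.
\]

\paragraph{Lotteries.} For $w\in[0,1]$ let
\begin{equation}\label{eq:lp}
Z(w)=\max\Big\{\sum_pq_p\,p\,d(p)\ :\ q\ge0,\ \ \sum_pq_p\le w,\ \ \sum_pq_p\,d(p)\le(1-3\eps)\ell\Big\},
\end{equation}
where $p$ ranges over the bid values in the sample. Fix an optimal solution $q(w)$ with at most two non-zero entries; a basic one will do. The function $Z$ is concave, non-decreasing and piecewise linear, and $Z(0)=0$. Hence $Z(w)=\int_0^w\sigma(u)\dd u$ for a non-increasing step function $\sigma\ge0$.

\paragraph{Simulation.} Do the following independently for each unsampled bidder $i$. Let $\by$ be the multiset of bids of the high bidders other than $i$. If $|\by|>3M$, then $i$ loses. Otherwise draw $u$ uniformly from $[0,1]$, and extend $\by$ to $N-1$ bids by adding phantoms that bid $\sigma(u)/N$. Let $P_i$ be the price that $\A_N$ offers against these bids, with $P_i=\infty$ if there is no offer.

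If $P_i\le\sigma(u)/N$, then $i$ receives a \emph{ticket}. Let $w_u(\by)$ be the probability of this given $u$, and let $w(\by)=\int_0^1w_u(\by)\dd u$. A ticket is labeled with price $p$ with probability $q_p(w(\by))/w(\by)$, and is otherwise unlabeled.

\paragraph{Allocation.} A high bidder who has not already lost wins if he has a ticket or if $b_i\ge P_i$. All low bidders see the same multiset $\bz$ of high bids, and so use the same solution $q=q(w(\bz))$. For each $p$ with $q_p>0$, consider the low bidders who hold a ticket labeled $p$ and bid at least $p$. The first
\[
c_p=\lfloor q_p\,d(p)+\eps\ell\rfloor
\]
of them in order of index win, or all of them if there are fewer. Every winner pays his threshold bid.

\subsection{Analysis}

\begin{claim}\label{cl:truthful}
The auction is truthful and never sells more than $\ell$ units.
\end{claim}

\begin{proof}
Realize all random choices by independent uniform variables, and fix these and $\bb_{-i}$. The bid of an unsampled bidder $i$ does not affect the sample or which other bidders are high. So it does not affect $P_i$, his ticket or its label. As his bid rises, he can only change from low to high. Without a ticket, he wins exactly when he is high and bids at least $P_i$. With a ticket, he wins whenever he is high. While he is low, the tickets of the others and the numbers $c_p$ do not depend on his bid. In that range he either never wins, or wins exactly when he bids at least his label. Thus the allocation is monotone.

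If there are more than $3M+1$ high bidders, they all lose. So at most $\eps\ell$ high bidders win. The at most two numbers $c_p$ sum to at most $(1-3\eps)\ell+2\eps\ell$.
\end{proof}

Fix $\bb$ and $J$. Let $S_k$ be the number of sampled bidders among the first $k$ in the ranking; for $k>n$, continue with fresh coins. Let $\G$ be the event that $|S_k-\eps k|\le\eps^2k$ for all $k\ge k_0$. By Hoeffding's inequality and the choice of $k_0$, we have $\Prob[\G]\ge1-\eps$.

\begin{claim}\label{cl:sample}
On $\G$ the following hold.
\begin{enumerate}
\item Every unsampled bidder of rank at most $M$ is high, and there are at most $3M$ high bidders.
\item For each sampled value $p$, at least $d(p)$ low bidders bid at least $p$.
\item For $KM<k\le n$ there is a sampled value $p_k\ge b_{(k)}$ with $d(p_k)\ge(1-6\eps)k$.
\end{enumerate}
\end{claim}

\begin{proof}
The first part follows from $S_M<2\eps M\le S_{3M}$.

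For the second, let $r$ be the number of all bids that are at least $p$, so that $S_r$ of them are sampled. If $r\le M$, then $(K-2)S_r<2M$ and $d(p)=0$. Otherwise $r\ge KS_r/(1+\eps)\ge(K-1)S_r$. Then at least $(K-2)S_r$ unsampled bidders bid at least $p$, and at most $3M$ of them are high.

For the third, $S_k\ge\eps(1-\eps)k>0$. Let $p_k$ be the least sampled value that is at least $b_{(k)}$. Then $d(p_k)\ge(1-2\eps)(1-\eps)k-3M\ge(1-6\eps)k$.
\end{proof}

Define
\[
X=\F m(\bz),\qquad \Phi=\int_0^1\max\{X,\sigma(u)\}\dd u .
\]

\begin{claim}\label{cl:revenue}
Conditional on any outcome of the sampling in $\G$, the expected revenue is at least $(1-6\eps)\Phi/\lambda$.
\end{claim}

\begin{proof}
Let $h=|\bz|$, so $h\le3M=\eps N$. Fix $u$, and consider the profile that consists of $\bz$ and $N-h$ phantoms bidding $\sigma(u)/N$. Its benchmark $\F m$ is at least $(1-\eps)\max\{X,\sigma(u)\}$. In this profile each high bidder faces the same opponents as in his own simulation for this $u$. Each phantom faces the opponents in a low bidder's simulation.

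We split the revenue of $\A_N$ on this profile into three parts. Let $r(u)$ be the expected amount that the high bidders pay at prices above $\sigma(u)/N$. At the other prices they pay at most $h\sigma(u)/N\le\eps\sigma(u)$. The phantoms pay at most $\sigma(u)w_u(\bz)$ in expectation. Since $\lambda<3$, we obtain
\begin{equation}\label{eq:sim}
r(u)+\sigma(u)w_u(\bz)\ge\Big(\frac{1-\eps}{(1+\eps)\lambda}-\eps\Big)\max\{X,\sigma(u)\}\ge\frac{1-5\eps}\lambda\max\{X,\sigma(u)\}.
\end{equation}
In the real auction, a high bidder with no ticket and with $b_i\ge P_i$ pays at least $P_i$. So the high bidders pay at least $\int_0^1r(u)\dd u$ in expectation.

Each low bidder independently holds a ticket labeled $p$ with probability $q_p$, and pays at least $p$ if he wins with it. By Claim~\ref{cl:sample}, the expected number of such winners is at least $\E[\min(\beta,c_p)]$, where $\beta$ is binomial with parameters $d(p)$ and $q_p$. We have $c_p\ge\E[\beta]+K$, and $(t-K)^+\le t^2/(4K)$ for all real $t$. Therefore
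\[
\E[(\beta-c_p)^+]\le\frac{\operatorname{Var}(\beta)}{4K}\le\eps\,q_p\,d(p).
\]
Thus the low bidders pay at least $(1-\eps)Z(w(\bz))$ in expectation. Finally, $\sigma$ is non-increasing, and $u\mapsto w_u(\bz)$ takes values in $[0,1]$ and has integral $w(\bz)$. Hence
\[
Z(w(\bz))=\int_0^{w(\bz)}\sigma(u)\dd u\ge\int_0^1\sigma(u)w_u(\bz)\dd u .
\]
Integrating~\eqref{eq:sim} over $u$ completes the proof.
\end{proof}

\begin{claim}\label{cl:benchmark}
Over the choice of $J$ and the sample, $\E[\ind_\G\Phi]\ge(1-(m+5)\eps)\,\EFO m(\bb)$.
\end{claim}

\begin{proof}
Let $\pi$ attain $\EFO m(\bb)$. Fix $J$ and put $w=\sum_{k>KM}\pi_k$. Splitting the integral that defines $\Phi$ at $w$ gives
\[
\Phi\ge Z(w)+(1-w)X\ge Z(w)+\sum_{k\le M}\pi_kX .
\]
On $\G$, place mass $(1-6\eps)k\pi_k/d(p_k)\le\pi_k$ on the price $p_k$ for each $k>KM$. This is feasible in~\eqref{eq:lp}, because $\sum_kk\pi_k\le\ell$. So
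\[
Z(w)\ge(1-6\eps)\sum_{k>KM}\pi_k\,k\,b_{(k)} .
\]
Now let $m\le k\le\min(M,n)$. If $\G$ holds and none of the first $m$ bidders is sampled, then $k-S_k\ge m$ high bidders bid at least $b_{(k)}$, and so $X\ge(k-S_k)b_{(k)}$. This condition fails with probability at most $(m+1)\eps$, and $\E[S_k]=\eps k$. Hence $\E[\ind_\G X]\ge(1-(m+2)\eps)\,k\,b_{(k)}$.

It remains to average over $J$. The intervals $(M,KM]$ for the $K$ values of $J$ are disjoint, so each $k$ lies in $(M,KM]$ with probability at most $\eps$. If $k\le k_0$, then $k\le M$ for every $J$. In general, conditional on a value of $J$ with $k\notin(M,KM]$, the term $\pi_k\,k\,b_{(k)}$ enters our bound on $\E[\ind_\G\Phi]$ with coefficient $1-(m+2)\eps$ or $(1-6\eps)\Prob[\G]$. Its final coefficient is therefore at least
\[
\min\big\{(1-\eps)(1-(m+2)\eps),\ (1-\eps)^2(1-6\eps)\big\}\ge1-\max\{m+3,\,8\}\,\eps .
\]
This proves the claim for $m\ge3$. For $m=2$ it gives the factor $1-8\eps$, and we recover one $\eps$ as follows. For a given $k$, at most one value of $J$ has $KM<k\le K^2M$. When $k>K^2M$, the proof of Claim~\ref{cl:sample} gives $d(p_k)\ge(1-3\eps-3\eps^2)k\ge(1-4\eps)k$, and the mass on $p_k$ may be raised to $(1-4\eps)k\pi_k/d(p_k)$ without losing feasibility. So the coefficient is at least $1-5\eps$ for all but two values of $J$, and its average is at least $1-7\eps$.
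\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:efficient}]
By Claims~\ref{cl:truthful}, \ref{cl:revenue} and~\ref{cl:benchmark}, the auction is truthful and feasible, and earns at least $(1-(m+11)\eps)\EFO m(\bb)/\lambda$. For large enough $K$ its ratio is at most $\lambda+\delta$.

Now let the bids lie in $\{1,\dots,2^L\}$. Let $g$ be the least concave non-decreasing function on $[0,\infty)$ that lies on or above the points $(0,0)$ and $(d(p),p\,d(p))$. Then $Z(w)=w\,g((1-3\eps)\ell/w)$ for $w>0$. So $\sigma$ has at most $n+1$ steps, and its values are the intercepts at $0$ of the linear pieces of $g$. The points have integer coordinates and $d(p)\le Kn$. Hence every non-zero bid given to $\A_N$ lies in $[1/(KnN),\,Kn2^L]$.

Let $\Gamma$ consist of $0$ and the numbers $(1+\eps)^j/(KnN)$ in this interval. Since $K$ and $N$ are bounded by constants, $|\Gamma|=O(L+\log n)$. On $\Gamma^N$ we may restrict prices to $\Gamma$, by rounding them up and discarding those above $\max\Gamma$. The best anonymous auction on $\Gamma^N$ is then the solution of a linear program with $O(|\Gamma|^N)$ variables and constraints. Its variables are the offer probabilities and the guaranteed fraction of $\F m$, and its value is at least $1/\lambda$. Rounding the opponents' bids down to $\Gamma$ turns it into an auction with ratio $(1+\eps)\lambda$ on all the profiles we use. We take this auction as $\A_N$.

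All the probabilities needed are now rational numbers computable in polynomial time. They can be sampled in expected polynomial time by revealing the bits of the uniform variables as required. Each winner pays his least winning bid, which is found by binary search.
\end{proof}

\section{Online Auctions}

An adversary chooses positive values, and the bidders arrive in uniformly random order. Each is offered a price that depends only on the earlier bids, and then his bid is revealed. No such auction has a ratio below $4$ against $\F2$, even for two bidders~\cite{KP13}.

\begin{theorem}\label{th:online}
There is an online auction with ratio $4$ against $\F2$ that does not need to know the number of bidders. If bids lie in $\{1,\dots,2^L\}$, it can be run in expected polynomial time.
\end{theorem}

By Theorem~\ref{th:main} and Proposition~\ref{pr:Fm}, for each $n\ge3$ there is an anonymous $n$-bidder auction $\mathcal C_n$ with ratio $2$ against $\F3$. The first bidder receives no offer. When the $n$-th bidder arrives, for $n\ge2$, let $\by$ be the earlier bids and let
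\[
R(\by)=\max_{2\le j\le n-1}(j+1)\,y_{(j)},
\]
with $R(\by)=0$ if $n=2$. He is priced as follows.
\begin{itemize}
\item If $2y_{(1)}>R(\by)$, offer $y_{(1)}$.
\item Otherwise toss a fair coin. On heads, offer $R(\by)/2$. On tails, make the offer that $\mathcal C_n$ makes against $\by$.
\end{itemize}

Let $\A$ be the offline auction that applies this rule to every bidder $i$ with $\by=\bb_{-i}$. As in~\cite{CGL15}, the quantity it has to cover is
\[
\Delta(\bb)=\sum_{i=1}^n\big(\F2(\bb)-\F2(\bb_{-i})\big).
\]

\begin{claim}\label{cl:online}
For all $n\ge2$ and all $\bb$, we have $4\A(\bb)\ge\Delta(\bb)$.
\end{claim}

\begin{proof}
Number the bidders so that $b_1\ge\dots\ge b_n$, and let $Y=\F3(\bb)$. Then $R(\bb_{-1})=Y$, and $R(\bb_{-i})\ge Y$ for every $i$.

Suppose first that $2b_2>Y$. Then $\F2(\bb)=2b_2$, and removing a bidder $i\ge3$ does not lower the benchmark. So $\Delta(\bb)\le4b_2$. Bidder $1$ is offered $b_2$ and accepts, which proves the claim in this case.

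Now suppose that $2b_2\le Y$. Then $\F2(\bb)=Y=kb_k$ for some $k\ge3$. Removing a bidder $i>k$ does not lower the benchmark. Removing a bidder $i\le k$ leaves it at least $(k-1)b_k$, because $k-1\ge2$. So $\Delta(\bb)\le Y$, and it suffices to show that $\A(\bb)\ge Y/4$.

If $2b_1\ge Y$, then with probability $1/2$ bidder $1$ is offered $Y/2$, and he accepts. If $2b_1<Y$, then every bidder is priced by the second part of the rule. Each then receives the offer of $\mathcal C_n$ with probability $1/2$, so $\A(\bb)\ge\frac12\mathcal C_n(\bb)\ge Y/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:online}]
Let $W(\bb)$ be the expected online revenue. We prove $4W(\bb)\ge\F2(\bb)$ by induction on $n$. For $n=1$ both sides are $0$. For $n\ge2$, each bidder is last with probability $1/n$, and the others precede him in uniformly random order. By the induction hypothesis and Claim~\ref{cl:online},
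\[
4W(\bb)=\frac1n\Big(\sum_i4W(\bb_{-i})+4\A(\bb)\Big)\ge\frac1n\Big(\sum_i\F2(\bb_{-i})+\Delta(\bb)\Big)=\F2(\bb).
\]

For the running time, recall that $\lambda^{(3)}_\infty$ is strictly less than $2$. We may thus take $\mathcal C_n$ from Theorem~\ref{th:efficient}, with $m=3$ and a fixed $\delta\le2-\lambda^{(3)}_\infty$, and make it anonymous by relabeling the bidders at random. Its offer to a bidder is his least winning bid, which is computed from the other bids by binary search.
\end{proof}

\section{Concluding Remarks}

Theorem~\ref{th:main} does not cover asymmetric benchmarks, such as the monotone-price benchmark of Leonardi and Roughgarden~\cite{LR12}. For these the full family~\eqref{eq:cgl} remains the only characterization we know, and it would be useful to find a small subfamily that suffices.

The exponent in the running time of Theorem~\ref{th:efficient} grows very quickly as $\delta\to0$, so the auction is not practical. We do not know a closed form for an exactly optimal auction against $\F2$. We have also not proved the conjecture of~\cite{CGL15} for each fixed supply. By Theorem~\ref{th:efficient}, it would be enough to show that the optimal $\ell$-unit ratio is non-decreasing in $\ell$.

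\end{document}
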